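\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{problem*}{Problem}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\D{\mathcal D}
\def\q{\mathfrak q}
\def\Crit{\operatorname{Crit}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\title[Energy levels of polyharmonic maps]{Finiteness of energy levels for polyharmonic maps between analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the critical dimension, polyharmonic maps have an energy gap above zero, and sequences of them lose energy only through bubbles. Neither fact says which energies occur. Let $m\ge2$, and let the $2m$-dimensional domain and the target be closed and real-analytic. We prove that the extrinsic or intrinsic $m$-polyharmonic maps obeying a given $W^{m,2}$ bound lie in finitely many connected components of the solution space, and hence have finitely many energies. This is the higher order analogue of a conjecture of Simon and Lin. Arbitrary bubble trees are allowed, and no nondegeneracy, symmetry or conformal invariance is assumed. As an application, for a generic analytic inhomogeneous term there are only finitely many solutions below each bound, so that bubbling does not occur.
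\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}
Rivi\`ere \cite{Ri} showed that the regularity of conformally invariant problems on surfaces comes from an antisymmetric potential in the Euler--Lagrange system. Lamm and Rivi\`ere \cite{LR}, and de Longueville and Gastel \cite{dLG}, found the same structure in systems of order $2m$ in dimension $2m$. Their model is the equation of extrinsic polyharmonic maps,
\begin{equation}\label{eq:poly}
\Delta^m u\perp T_uN,\qquad u\colon \R^{2m}\to N\subset\R^K .
\end{equation}
Its weak solutions in $W^{m,2}_{\rm loc}$ are smooth, by Gastel and Scheven \cite{GS}. With bubbling analysis in view, Guo, Xiang and Zheng \cite{GXZ} developed the sharp $L^p$ theory of these systems with an inhomogeneous term. One of their conclusions is an energy gap: entire solutions of small energy are trivial.

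A bounded sequence of solutions need not converge. The energy it loses is a sum of energies of entire solutions, called bubbles. This was proved in \cite{HM,LaR,WZ} for $m=2$, and by Ai and Yin \cite{AY} for \eqref{eq:poly} in general. Such results are known as energy quantization. They leave open whether the quanta form a discrete set.

For harmonic two-spheres in an analytic target, discreteness was conjectured by Simon and by Lin \cite{Lin}. Simon's inequality \cite{Si} shows that energies cannot accumulate along a convergent sequence; see also \cite{AS,Fe}. Rupflin \cite{Ru} excluded accumulation at the first level where bubbling matters, for generic three-dimensional targets. For $m\ge2$ we know of no result that allows bubbling, even for round spheres as targets. There are three obstacles.

i) The neighbourhoods on which Simon's inequality holds shrink as bubbles form.

ii) The effect of a neck of length $L$ is described by a series in $e^{-L}$ and $Le^{-L}$ which cannot be expected to converge. Several necks, of unrelated lengths, interact.

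iii) For $m\ge2$ no classification of bubbles is available. The metric of the domain cannot be removed by a conformal change, and it perturbs the highest order terms on every neck.

\begin{problem*}
Does the energy gap at level zero persist at every level when the data are analytic? Can infinitely many essentially different solutions arise through bubbling?
\end{problem*}

We answer the first question affirmatively and the second negatively.

\subsection{Main results}
Throughout, $m\ge2$, $(M,g)$ is a closed real-analytic Riemannian manifold of dimension $2m$, and $N\subset\R^K$ is a closed real-analytic submanifold. We call
\begin{equation}\label{eq:energy}
\E(u)=\int_M\tfrac12|\nabla^mu|^2+\mathcal R(x,u,\nabla u,\dots,\nabla^mu),\qquad u\colon M\to N,
\end{equation}
an \emph{admissible energy} if $\mathcal R$ is a finite sum of contractions
\[
c(x,u)\,\#\,\nabla^{j_1}u\,\#\cdots\#\,\nabla^{j_l}u,\qquad l\ge0,\quad 1\le j_i\le m,\quad \textstyle\sum j_i\le 2m,
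\]
where $c$ is analytic on $M\times N$ and at most one $j_i$ equals $m$. The number $\sum j_i$ is the \emph{weight} of the term.

After integration by parts, this class contains the extrinsic energies $\frac12\int|\nabla^mu|^2$ and $\frac12\int|\Delta^{m/2}u|^2$. It contains the intrinsic energy of \cite{GS}, and for $m=2$ the bienergy $\frac12\int|\tau(u)|^2$. It also contains $\frac12\int u\cdot P_{2m}u$, where $P_{2m}$ is the conformally covariant operator of \cite{GJMS}. Let $\Crit(\E)$ be the space of smooth critical points, with the $C^\infty$ topology.

\begin{theorem}[Finiteness]\label{thm:main}
Let $\E$ be admissible and $\Lambda>0$. The critical points with $\|u\|_{W^{m,2}}\le\Lambda$ lie in finitely many connected components of $\Crit(\E)$, and $\E$ is constant on each component. In particular, $\E$ takes only finitely many values on these critical points.
\end{theorem}

The extrinsic energies control the $W^{m,2}$ norm, so there is a gap at every level.

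\begin{corollary}[Discreteness of the energy spectrum]\label{cor:gap}
The critical values of an extrinsic energy on $M$ form a closed discrete set. So do the energies $\frac12\int_{\R^{2m}}|\nabla^mu|^2<\infty$ of smooth solutions of \eqref{eq:poly}.
\end{corollary}

Our second theorem concerns the inhomogeneous equation. It gives compactness with no sign or curvature condition. Let $\mathcal F$ be a separable Banach space of analytic maps $M\to\R^K$ that embeds continuously in $C^\infty$ and is dense in $L^2$.

\begin{theorem}[Generic compactness]\label{thm:generic}
Let $\E$ be admissible. For all $f$ in a residual subset of $\mathcal F$, the energy $\E(u)-\int_Mf\cdot u$ has only finitely many critical points in each bounded subset of $W^{m,2}$.
\end{theorem}

Analyticity cannot be dropped from Theorem \ref{thm:main}.

\begin{example}
Let $F>0$ be a smooth $2\pi$-periodic function with infinitely many critical values, and let $N=\{(\cos s,\sin s,F(s)x):s\in\R,\ x\in S^{2m}\}$. On $M=S^{2m}$ we have $(\nabla^m)^*\nabla^mx=cx$ with $c>0$. Hence $u_s(x)=(\cos s,\sin s,F(s)x)$ is critical for $\frac12\int|\nabla^mu|^2$ whenever $F'(s)=0$. Its energy is a fixed multiple of $F(s)^2$.
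\end{example}

\subsection{Strategy of the proof}
There are three steps.
\begin{enumerate}
\item We solve the equation on a neck of \emph{complex} length. The indicial roots of $\Delta^m$ are integers, so increasing the length by $2\pi i$ has almost no effect. Estimates for iterated differences then give an asymptotic expansion in $e^{-L}$, with polynomial coefficients and Gevrey bounds.
\item We prove that finite systems of equations built from such functions, in any number of lengths, have finitely many connected components.
\item We show that the solutions near any bubble tree are described by one such equation.
\end{enumerate}

Several ideas are borrowed. The boundary value problem on the neck is of Shilnikov's type \cite{Sh}, and Gevrey bounds for near-identity maps go back to Neishtadt \cite{Ne}. The use of the Phragm\'en--Lindel\"of principle to control Dulac series is due to Ilyashenko \cite{Il}. Kaiser, Rolin and Speissegger \cite{KRS} proved tameness of such functions when there are no logarithmic terms. Our elimination of variables follows \cite{DD,DS}, and our choice of regular equations follows Wilkie \cite{Wi}. The recent preprint \cite{OA} on limit cycles also rests on asymptotic expansions in complex domains; we do not use it.

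Section \ref{sec:prelim} collects definitions and auxiliary results. The three steps occupy Sections \ref{sec:neck}, \ref{sec:tame} and \ref{sec:global}. One lemma is proved in the appendix. The letter $C$ denotes constants that may change from line to line.

\section{Preliminaries and auxiliary results}\label{sec:prelim}

\subsection{The Euler--Lagrange system}
Let $\Pi$ be the nearest point projection onto $N$, which is analytic near $N$. Since $\mathcal R$ is affine in $\nabla^mu$, the Euler--Lagrange equation expresses the tangential part of $\Delta_g^mu$ through derivatives of order less than $2m$. Applying $\Delta_g^m$ to $u=\Pi(u)$ does the same for the normal part. Thus an $N$-valued map is critical if and only if
\begin{equation}\label{eq:EL}
\Delta_g^mu=G(x,u,\nabla u,\dots,\nabla^{2m-1}u).
\end{equation}
Here $G$ is a polynomial of weight at most $2m$ in the derivatives. We extend its coefficients analytically to all $u$ near $N$. Smooth solutions of such an elliptic system are analytic \cite{Mo}.

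\begin{lemma}\label{lem:eps}
There are $\epsilon_0,r_0>0$ with the following property. If $u\in\Crit(\E)$, $r\le r_0$ and $\int_{B_r}|\nabla u|^{2m}\le\epsilon\le\epsilon_0$, then $r^j|\nabla^ju|\le C_j(\epsilon)$ on $B_{r/2}$ for all $j\ge1$, and $C_j(\epsilon)\to0$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
Maximize $(r-|x|)\sum_{1\le j<2m}|\nabla^ju|^{1/j}$ over $B_r$. Suppose the maxima are unbounded along a sequence with $\epsilon\to0$, and rescale at the maximum points. By elliptic estimates the rescaled maps converge smoothly to a nonconstant map with $\int|\nabla u|^{2m}=0$, which is absurd. So the maxima are bounded for small $\epsilon$. Elliptic estimates and interpolation finish the proof.
\end{proof}

\begin{lemma}\label{lem:const}
$\E$ is locally constant on $\Crit(\E)$.
\end{lemma}
\begin{proof}
As in \cite{Si}, apply the Lyapunov--Schmidt reduction to \eqref{eq:EL}, and impose $\Pi(u)=u$. The critical points near a given one form an analytic subset of a finite dimensional analytic submanifold of $H^s$, for large $s$. Such a set is locally connected by piecewise analytic arcs \cite{BM}, and the derivative of $\E$ along these arcs vanishes.
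\end{proof}

\subsection{Dulac functions}
A \emph{Dulac curve} in a complex Banach space $X$ is a holomorphic map $\D$ from a sector $\{\re L>L_0,\ |\im L|<c\re L\}$ to $X$ with the following property. There are $\kappa>0$ and $X$-valued polynomials $P_1,P_2,\dots$ such that, for all $n\ge1$,
\begin{equation}\label{eq:dulac}
\|P_n(L)\|\le(n|L|)^{\kappa n},\qquad
\Big\|\D(L)-\sum_{1\le a<n}P_a(L)e^{-aL}\Big\|\le(n|L|)^{\kappa n}|e^{-nL}|.
\end{equation}
The function $e^{-L}$ is an example.

A \emph{box of level $k$} is a set $Z\times[L_0,\infty)^k\times\R^{k'}$, where $Z$ is a product of compact intervals. Its points are written $x=(z,L,w)$. A \emph{Dulac function of level $k$} is an analytic function on a neighbourhood of the box that has the following form near each point of $Z\times[L_0,\infty]^k$, for all $w$. The $L_j$ that are finite at this point are counted as $z$-variables. With $j$ running over the others, the function is a polynomial in $w$, $L_j$ and $e^{L_j}$, with coefficients
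\begin{equation}\label{eq:coef}
\Phi\big(z,(\D_j(L_j))_j\big).
\end{equation}
Here the $\D_j$ are Dulac curves, and $\Phi$ is bounded and holomorphic near the given value of $z$ and the origins of the Banach spaces.

If $\D$ is a Dulac curve, then so are $\D'$, its conjugate, and the curve $L\mapsto\D(L+i\,\cdot)$ with values in the bounded holomorphic maps on a disc. Hence Dulac functions of level $k$ form a ring closed under differentiation. They extend holomorphically to small $\im z$ and $\im L$, and the real and imaginary parts of the extension are again Dulac functions of level $k$, with $\im z$ and $\im L$ as new $z$-variables. A \emph{sign condition} is one of $f>0$, $f=0$, $f<0$.

\begin{theorem}\label{thm:tame}
A subset of a box defined by finitely many sign conditions on real Dulac functions has finitely many connected components.
\end{theorem}

We recognize Dulac curves by a criterion that is proved in the appendix. Put $\mathsf Df(L)=f(L+2\pi i)-f(L)$.

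\begin{lemma}\label{lem:diff}
Let $c>0$, and let $f$ be a bounded holomorphic map from $\mathcal O=\{\re L>L_0,\ |L|<e^{c\re L}\}$ to $X$. Suppose that
\[
\|\mathsf D^jf(L)\|\le C2^je^{-cj\re L}\qquad\text{whenever } L,\ L+2\pi ij\in\mathcal O .
\]
Then $f$ is the sum of a constant and a Dulac curve.
\end{lemma}

\section{Neck analysis via complex lengths}\label{sec:neck}

\subsection{The system on the cylinder}
Work in an analytic chart and put $\Gamma(a)=(g_{\alpha\beta}(a))^{-1/2}$. Around a centre $a$ we use the coordinates
\[
x=a+r(t)\Gamma(a)\theta,\qquad r'=-r,\quad\theta\in S^{2m-1}.
\]
On spherical harmonics of degree $\ell$, the Euclidean operator $r^{2m}\Delta^m$ is
\[
\mathcal P=\prod_{j=0}^{m-1}\big(\partial_t^2-(\ell+2j)^2\big).
\]
Multiply \eqref{eq:EL} by $r^{2m}$ and divide by the coefficient $1+O(r)$ of $\partial_t^{2m}u$. Then $\mathcal Pu$ equals a sum of terms that are at least quadratic in $r$ and the derivatives of $u$. Derivatives of order $2m$ occur in these terms only linearly and with a factor $r$, and $\partial_t^{2m}u$ does not occur.

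Let $p(t)$ be the mean of $u(t,\cdot)$, and set
\[
Z=(r,Z_0,\dots,Z_{2m-1})=(r,\,u-p,\,\partial_tu,\dots,\partial_t^{2m-1}u).
\]
Let $H_\sigma$ be the space with norm $\|Z\|_\sigma=|r|+\sum_j\|Z_j\|_{B^{4m+\sigma-j}_{2,\infty}}$. The Besov norm is a supremum over dyadic blocks of degrees $\ell$. The equation becomes
\begin{equation}\label{eq:ode}
Z'=AZ+Q(a,p,Z),\qquad p'=bZ,
\end{equation}
where $bZ$ is the mean of $Z_1$. The Besov spaces involved are algebras. So, for $\sigma=0,1$, the map $Q\colon H_\sigma\to H_{\sigma-1}$ is holomorphic for small $Z$ and for complex $(a,p)$ near the chart times $N$. It vanishes to second order at $Z=0$.

The operator $A$ preserves each degree and is diagonalizable there, with integer eigenvalues. Its kernel corresponds to the solutions $u=qt$. Let $P^s,P^0,P^u$ be the projections for the negative, zero and positive eigenvalues. Write $Z^s=P^sZ$ and $Z^u=P^uZ$, and identify $P^0Z$ with a vector $q$.

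In degree $\ell\ge1$, in the variables $\ell^{-j}Z_j$, the matrix $A/\ell$ is uniformly bounded and has eigenvalues $\pm(1+2j/\ell)$. Hence the projections are uniformly bounded, and $\|e^{tA}P^s\|\le C(1+\ell|t|)^{m-1}e^{-\ell\re t}$ for $\re t>0$. The same holds for $e^{-tA}P^u$. In every degree, therefore,
\begin{equation}\label{eq:semi}
\|e^{tA}P^s\|+\|e^{-tA}P^u\|\le C\Big(\frac{|t|}{\re t}\Big)^{m-1}e^{-\frac34\max(\ell,1)\re t},\qquad\re t>0 .
\end{equation}
Integration in $t$ gains a factor $1/\ell$ on each dyadic block. So Duhamel's formula maps $L^\infty_tH_0$ to $L^\infty_tH_1$.

\subsection{Decay along a neck}
The following is a variant of the estimate of Ai and Yin \cite{AY}. We need an explicit rate.

\begin{lemma}\label{lem:decay}
Let $u\in\Crit(\E)$ with $\|u\|_{W^{m,2}}\le\Lambda$. Suppose $\|Z\|_1\le\eta$ on $[-T-1,T+1]$, where $\eta$ is small depending on $\Lambda$. Then, with $d(t)=T-|t|$,
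\[
\|Z(t)\|_1\le C(\Lambda)\,\eta^{1/2}e^{-d(t)/2}\qquad\text{for } |t|\le T .
\]
\end{lemma}
\begin{proof}
Fix $t_0\in[-T,T]$. Let $\omega$ and $\omega_h$ be the suprema of $\|Z\|_1$ and $\|Z^s+Z^u\|_1$ over $[t_0,t_0+1]$. We first prove the Pohozaev inequality
\begin{equation}\label{eq:poho}
|q(t_0)|^2\le C\omega(\omega_h+\omega^2)+Cr(t_0).
\end{equation}

Let $y=\Gamma(a)^{-1}(x-a)$. Consider the inner variation of $\E$ by the field $\chi(t)y$, where $\chi=0$ for $t\le t_0$ and $\chi=1$ for $t\ge t_0+1$. This variation vanishes. We compute it after a change of variables, so that it involves only derivatives of $u$ of order at most $m$. Let $\mathcal L_0$ be the part of the Lagrangian of weight $2m$, with $x$ frozen at $a$. The remaining part contributes $O(r(t_0))$, by H\"older's inequality and the bounds $\|\nabla^ju\|_{L^{2m/j}}\le C(\Lambda)$.

Since $\mathcal L_0$ is dilation invariant, it contributes only on $[t_0,t_0+1]$. Its terms of degree at least three give $O(\omega^3)$ there. The term $\frac12|\partial^mu|^2$ gives a quadratic form in the derivatives of $u$. Since $q'=O(\omega^2)$, these derivatives differ from those of $q(t_0)t$ by $O(\omega_h+\omega^2)$.

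For $u=qt$ the integrand of the quadratic form is a combination of $\chi',\chi'',\dots$ with constant coefficients. Stretching $t$ linearly shows that the coefficient of $\chi'$ is $\pm\frac12c_0|q|^2$, where $c_0=\int_{S^{2m-1}}|\partial^m\log|y||^2>0$. The higher derivatives of $\chi$ have integral zero. This proves \eqref{eq:poho}.

Now let $S=\sup e^{d/2}\|Z\|_1$ over $[-T-1,T+1]$. Duhamel's formula and \eqref{eq:semi} give $\|Z^s+Z^u\|_1\le C\eta(1+S)e^{-d/2}$. Also $r\le\eta e^{-d}$. Together with \eqref{eq:poho} this yields
\[
S^2\le C\eta^2(1+S)^2+C\eta S(1+S)+C\eta ,
\]
and so $S\le C\eta^{1/2}$.
\end{proof}

\subsection{Dependence on the length}
We consider \eqref{eq:ode} on $[-3L,3L]$ with the conditions
\begin{equation}\label{eq:bvp}
p(-3L)=p_0,\qquad Z^s(-3L)=\phi^s,\qquad Z^u(3L)=\phi^u,\qquad q(0)=e^{-L}\nu .
\end{equation}
The data are $\mathbf d=(a,p_0,\nu,\phi^s,\phi^u)$, with $\phi^s,\phi^u\in H_1$. Put $d(t)=3\re L-|\re t|$ and $\mathsf w=e^{-d/3}$. The two sets $\{1\le d\le3\}$ are called the \emph{collars}, and we identify them with fixed cylinders.

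\begin{proposition}\label{prop:neck}
There are $\eta_1,\eta_2,L_0>0$, uniform for $p^0\in N$ and for $a^0$ in a compact part of the chart, with the following properties. Let $\mathbb B$ be the complex ball of radius $\eta_1$ about $(a^0,p^0,0,0,0)$.
\begin{enumerate}
\item For $\mathbf d\in\mathbb B$ and $L>L_0$, problem \eqref{eq:ode}, \eqref{eq:bvp} has exactly one solution with $\|Z\|_1\le\eta_2\mathsf w$. It depends continuously on $(L,\mathbf d)$.
\item Let $\mathcal T(L)(\mathbf d)$ be the restriction of this solution $u$ to the collars. For each $s$, $\mathcal T$ is the sum of a constant and a Dulac curve in the space of bounded holomorphic maps from $\mathbb B$ to $H^s(\text{\rm collars})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Contraction along a complex path.

Let $\re L>L_0$ and $|L|<e^{\re L/4m}$. Put $t_L=\re L+3i\im L$, and join $-3L$ to $3L$ by the polygon with corners $\pm t_L$. Its two outer segments are horizontal. On the middle segment, $d\ge2\re L$.

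We introduce a parameter $\zeta\in\C$ with $|\zeta|\le R:=e^{\re L/4}$. Let $\beta=\zeta$ on the middle segment and $\beta=1$ elsewhere. With $p(t)=p_0+\int_{-3L}^t\beta\,bZ$, we solve
\begin{align*}
Z(t)={}&e^{(t+3L)A}\phi^s+e^{(t-3L)A}\phi^u+e^{-L}\nu+\int_0^tP^0\beta Q\,ds\\
&+\int_{-3L}^te^{(t-s)A}P^s\beta Q\,ds-\int_t^{3L}e^{(t-s)A}P^u\beta Q\,ds
\end{align*}
in the norm $\sup\|Z\|_1/\mathsf w$. The original problem is the case $\zeta=1$.

We have $\|Q\|_0\le C\eta_2^2\mathsf w^2$ and $\mathsf w(s)\le\mathsf w(t)e^{|\re(t-s)|/3}$. By \eqref{eq:semi}, the pairs $s,t$ on one horizontal segment contribute at most $C\eta_2^2$ to the norm of the last two integrals. For every other pair,
\[
e^{-|\re(t-s)|/3}\,\mathsf w(s)\le e^{-2\re L/3}.
\]
Since $\frac34>\frac23$, these pairs contribute at most $C\eta_2^2R|L|^me^{-2\re L/3}\le C\eta_2^2$. The same gain controls the middle segment in the first two terms, in the $P^0$ integral and in $p$. Also $|e^{-L}|=\mathsf w(0)\le\mathsf w$.

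So the right hand side has norm at most $C(\eta_1+\eta_2^2)$, and $|p-p_0|\le C\eta_2$. In the same way its Lipschitz constant is at most $C\eta_2$. For $\eta_1\ll\eta_2\ll1$ there is a unique fixed point, and it is holomorphic in $(\zeta,\mathbf d)$. This gives (1).

\textbf{Step 2.} Differences for a truncated system.

Project $Q$, $\phi^s$ and $\phi^u$ onto the degrees $\ell\le\ell_0$. Step 1 holds with constants independent of $\ell_0$, and the system is now a holomorphic ordinary differential equation in finite dimensions. For $\zeta=1$ its solution is unchanged by small deformations of the path. It is therefore holomorphic in $L$.

Fix $L$, and let $f(\zeta,k)$ be the restriction of $u$ to the collars when $L$ is replaced by $L+2\pi ik$, $0\le k\le j$. We claim that the coefficient of $\zeta^l$ in $f(\zeta,k)$ is a polynomial in $k$ of degree at most $l$.

The claim is an analytic identity in $\mathbf d$. So we may take $\nu,\phi^s,\phi^u$ as small as we like, depending on $\ell_0$, $L$ and $j$. Near the equilibria $Z=0$, the flow of $Z'=AZ+\zeta Q$, $p'=\zeta bZ$ is then independent of the path. Hence the flow from $0$ to $\pm(t_L+6\pi ik)$ is the flow from $0$ to $\pm t_L$ composed with $\mathcal M_\zeta^{\pm k}$, where $\mathcal M_\zeta$ is the flow for time $6\pi i$. The outer segments and the conditions \eqref{eq:bvp} do not depend on $k$.

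Since $e^{2\pi iA}=I$, the map $\mathcal M_0$ is the identity. Thus composition with $\mathcal M_\zeta$, minus the identity, raises the order in $\zeta$. By the binomial formula, $\mathcal M_\zeta^{\pm k}$ is a formal power series in $\zeta$ and $\zeta k$. The conditions \eqref{eq:bvp} determine $(p(0),Z(0))$ by the implicit function theorem, because their linearization at $Z=0$, $\zeta=0$ is invertible. So $f$ is also a power series in $\zeta$ and $\zeta k$. This proves the claim.

By Cauchy's inequality the coefficient of $\zeta^l$ has $L^2$ norm at most $CR^{-l}$. The $j$-th difference in $k$ annihilates the terms with $l<j$. Setting $\zeta=1$, we obtain for the truncated system
\begin{equation}\label{eq:Dj}
\|\mathsf D^j\mathcal T(L)(\mathbf d)\|_{L^2}\le C2^je^{-j\re L/4},
\end{equation}
whenever $L$ and $L+2\pi ij$ satisfy the assumptions of Step 1.

\textbf{Step 3.} Conclusion.

As $\ell_0\to\infty$, the truncated solutions are bounded in $H_1$ and equicontinuous in $H_0$. The embedding $H_1\subset H_0$ is compact, and $Q\colon H_0\to H_{-1}$ is continuous. So they converge to the fixed point of Step 1. Holomorphy in $L$ and \eqref{eq:Dj} pass to the limit.

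On the horizontal segments, $u$ is bounded in $C^{2m}$ and solves a system whose principal part is a small complex perturbation of $\mathcal P$. Interior elliptic estimates bound $u$ on the collars in $H^{2s}$. Interpolating with \eqref{eq:Dj} gives $\|\mathsf D^j\mathcal T(L)(\mathbf d)\|_{H^s}\le C2^je^{-j\re L/8}$. Now (2) follows from Lemma \ref{lem:diff}.
\end{proof}

\section{Finiteness for systems of Dulac functions}\label{sec:tame}

In this section we prove Theorem \ref{thm:tame} by induction on the level. The numbers of $z$- and $w$-variables are arbitrary at each level.

\subsection{Regular manifolds and complex curves}
Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $i$, and the phrase ``for most $i$'', refer to it. Given a \emph{gauge} $\omega_i\to\infty$, we call a sequence $s_i$
\begin{itemize}
\item \emph{moderate} if, for every $\epsilon>0$, we have $|s_i|\le e^{\epsilon\omega_i}$ for most $i$;
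\item \emph{tiny} if, for some $\epsilon>0$, we have $|s_i|\le e^{-\epsilon\omega_i}$ for most $i$.
\end{itemize}
A sequence is not tiny exactly when its reciprocal is moderate. Put $\rho_0=2+|w|^2+\sum_j|e^{2L_j}|$. Each Dulac function is bounded by a power of $\rho_0$, also for small $\im z$ and $\im L$.

A \emph{regular manifold} is a set $B=\{\psi_1=\dots=\psi_e=0,\ h\ne0\}$. Here $\psi_j$ and $h$ are real Dulac functions, and $h$ is a multiple of an $e\times e$ Jacobian minor of $\psi$. The coordinates omitted from the minor are local coordinates on $B$, and derivatives in them are called \emph{tangential}. A tangential derivative of a Dulac function becomes a Dulac function after multiplication by a power of $h$. A sequence $b_i\in B$ is \emph{regular} if $\rho_0(b_i)$ and $1/h(b_i)$ are moderate. We write $B_\C$ for the set of complex solutions.

We prove two statements together.
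\begin{itemize}
\item[$(F_k)$] Theorem \ref{thm:tame} holds at levels at most $k$.
\item[$(Q_k)$] At levels at most $k$, let $b_i\in B$ be regular for some gauge. If a Dulac function and all its tangential derivatives are tiny at $b_i$, then it vanishes on $B$ near $b_i$, for most $i$.
\end{itemize}

\begin{lemma}[Descent]\label{lem:desc}
Assume $(Q_k)$, and let $b_i\in B$ be regular. Suppose $f(b_i)$ is tiny, but $f$ does not vanish identically on $B$ near $b_i$. Then $b_i$ is joined in $B$, by arcs of tiny length, to a regular sequence on a regular manifold $B'\subset B$ with $\dim B'=\dim B-1$.
\end{lemma}
\begin{proof}
By $(Q_k)$, some tangential derivative $\psi_{e+1}$ of $f$, of order $\ge0$, is tiny and has a first tangential derivative that is not tiny. Clear denominators, add the equation $\psi_{e+1}=0$, and multiply $h$ by the new minor. All second derivatives are moderate on balls whose radius is not tiny. So Newton's method gives a zero of $\psi_{e+1}$ on $B$ at tiny distance.
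\end{proof}

\begin{lemma}[Complex curves]\label{lem:curve}
Assume $(F_k)$ and $(Q_k)$. Let $\tau$ be a $w$-coordinate, and let $b_i\in B$ be regular for the gauge $\tau(b_i)\to+\infty$. Let $U=\{|z-z^0|<r_1,\ L_j>L_*\ \text{for all }j\}$ have closure in the interior of the box. Suppose that $b_i\in U$ and that $h=0$ on $\partial U$. Put $\rho=\rho_0+|h|^{-2}$. Then there is a curve $\gamma\colon[T,\infty)\to B\cap U$ with $\tau(\gamma(s))=s$ such that:
\begin{enumerate}
\item most $b_i$ are joined to $\gamma$ by paths in $B\cap U$ on which $\tau-\tau(b_i)\to0$ and $\log\rho=o(\tau)$ uniformly;
\item for every $C$, the curve extends holomorphically into $B_\C$ on a half-strip $\{\re s>T_C,\ |\im s|<C\}$. There $\log\rho(\gamma(s))=o(|s|)$, and the $z$- and $L$-components of $\gamma(s)-\gamma(\re s)$ tend to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Reduction to dimension one.

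By $(F_k)$, most $b_i$ lie in one component $B^0$ of $B\cap U$. The function $\tau$ is unbounded on $B^0$, so $\dim B\ge1$. Suppose $\dim B\ge2$. Then $d\tau\wedge dx_j\not\equiv0$ on $B^0$ for some coordinate $x_j$. Hence $d\tau\wedge d\tilde\rho\not\equiv0$ for $\tilde\rho=\rho$ or for $\tilde\rho=\rho+x_j^2$.

The set $\{x\in B^0:\tau=\tau(b_i),\ \tilde\rho\le\tilde\rho(b_i)\}$ is compact and semianalytic. Move $b_i$, within its component of this set, to a minimum point of $\tilde\rho$ on that component. The new sequence is regular, and $d\tau\wedge d\tilde\rho$ vanishes on it. Lemma \ref{lem:desc} now lowers the dimension. After finitely many repetitions, $\dim B=1$.

On a component of a regular curve, a Dulac function vanishes identically or has finitely many zeros, by $(F_k)$. So every quotient of Dulac functions is monotone near each end, and has a limit there in $[-\infty,\infty]$. The $b_i$ tend to an end of $B^0$, which we parametrize by $\tau$. This is $\gamma$, and (1) holds.

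The minor of $\psi$ that omits $\tau$ is nonzero on this end. It is not tiny at $b_i$, since otherwise Lemma \ref{lem:desc} would lead to dimension zero. We include it as a factor of $h$. Then $\tau$ is a local coordinate on $B_\C$.

\textbf{Step 2.} Continuation.

Let a prime denote $d/d\tau$ on $B_\C$. Let $v$ be the vector whose entries are all $z_j'$, all $L_j'$, $h'/h$, the $w_j'$ with $w_j$ bounded on $\gamma$, and the $w_j'/w_j$ with $w_j$ unbounded on $\gamma$. Each entry has a limit along $\gamma$. It is the derivative of a function that is $o(\tau)$ along the sequence $b_i$, so the limit is zero. In particular $\log\rho=o(\tau)$ on $\gamma$.

Fix $C$, and let $\delta>0$ be small. By Sard's theorem we may assume that $\delta^2$ is a regular value of $|v|^2$, both on $B_\C$ and on $B_\C\cap\{\im\tau=C\}$. Continue $\gamma$ from a large real $s$ along $s+iy$, $0\le y\le C$. As long as $|v|\le\delta$, the curve stays in a compact subset of $B_\C$. Let $y(s)$ be the first value of $y$ with $|v|=\delta$, or $C$ if there is none.

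Consider the smooth real curve $\mathcal B=\{|v|=\delta\}\subset B_\C$. Apply $(F_k)$ to real and imaginary parts. It shows that $\re\tau$ has finitely many critical values on $\mathcal B$, and that $\mathcal B$ meets $\{\im\tau=C\}$ in finitely many points. For large $s$, therefore, the vertical continuation meets $\mathcal B$ transversally and never at height $C$. It follows that the set of large $s$ with $y(s)<C$ is open and closed, and that $y$ is continuous on it.

Suppose this set contains all large $s$. Then $v\circ\gamma$ is bounded and holomorphic on the Jordan domain $\{s>T',\ 0<y<y(s)\}$. It tends to $0$ along the lower boundary. The upper boundary is an end of $\mathcal B$, so by $(F_k)$ the vector $v$ has a limit along it, of norm $\delta$. But by Lindel\"of's theorem, the limits of a bounded holomorphic function along the two boundary arcs at a boundary point of a Jordan domain are equal. This is a contradiction.

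Hence $|v|\le\delta$ on the half-strip of height $C$, for large $\re s$. The lower half follows by conjugation. Since $\delta$ can be arbitrarily small, (2) follows.
\end{proof}

\subsection{A ring of expansions in the smallest scale}\label{sec:ring}
Let $k\ge1$, assume $(F_{k-1})$ and $(Q_{k-1})$, and let $x_i$ be a sequence in a box of level $k$. If some $L_j(x_i)$ is bounded, the sequence lies in a box of lower level. So assume that all $L_j(x_i)\to\infty$. We regard each bounded $w_j$, and the reciprocal of each unbounded $w_j$, as a $z$-variable. After clearing denominators there are no $w$-variables.

Let $\tau=L_1$ be the largest of the $L_j$ along the sequence, and put $\lambda=e^{-\tau}$. For $j\ge2$ write
\[
L_j=c_j\tau+\tilde L_j,\qquad c_j\in[0,1],\quad\tilde L_j(x_i)=o(\tau(x_i)),
\]
and set $c_1=1$, $\tilde L_1=0$. If $\tilde L_j(x_i)$ is bounded, regard $\tilde L_j$ as a $z$-variable. Otherwise regard $\pm\tilde L_j$ as an $L$-variable. Regard $\tau$ as a $w$-variable. In these coordinates the level is at most $k-1$. Let $\mathcal S$ be the ring of germs of real Dulac functions in them, at the limit point $(z^0,\infty)$. In this subsection $z$, $L$ and $\rho_0$ without indices refer to the new coordinates, and the gauge is $\tau(x_i)$.

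Start with the whole space and apply Lemma \ref{lem:desc} as often as possible. We obtain a regular manifold $B=\{\psi=0,\ h_0\ne0\}$ of some codimension $e$, and a regular sequence $b_i\in B$ at tiny distance from $x_i$, such that
\begin{equation}\label{eq:generic}
\text{each } f\in\mathcal S\text{ vanishes on }B\text{ near }b_i,\text{ or is not tiny at }b_i .
\end{equation}
Let $\mathbb F$ be the fraction field of $\mathcal S$ modulo the functions of the first kind.

By $(F_{k-1})$, $\tau$ is not constant on $B$ near $b_i$. So some minor of $\psi$ that omits $\tau$ is not tiny, and we may assume that $h_0$ is a multiple of it. Let $x(b,Y)$ be the point near $b\in B_\C$ with $\psi(x)=Y\in\C^e$ whose coordinates outside this minor are those of $b$. In particular $\tau(x(b,Y))=\tau(b)$. After a tiny change of $b_i$, we have $x_i=x(b_i,Y_i)$ with $Y_i$ tiny.

A \emph{weight} is a function $\rho=(\rho_0+|h|^{-2})^\mu$, where $h\in\mathcal S$ is a multiple of $h_0$ that is nonzero in $\mathbb F$, and $\mu$ is large. To \emph{enlarge} $\rho$ is to replace $h$ by a multiple and increase $\mu$. Let
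\[
\Omega_\rho=\{|z-z^0|<1/\mu,\ \re L>\mu,\ |\im L|<1/\mu,\ |\arg\tau|<1/\mu\}.
\]
Let $W_\rho$ be the component of $\{b\in B_\C\cap\Omega_\rho:\rho|\lambda|<1\}$ that contains most $b_i$. To see that it exists, multiply $h$ by the defining functions of a small set $U$ and apply Lemma \ref{lem:curve}. That lemma also shows that most $b_i$ lie in a single component of the real part of $W_\rho$, and that $W_\rho$ contains the half-strips of a curve $\gamma$. For large $\mu$, the map $x(b,Y)$ is defined on
\[
\mathcal W_\rho=\{b\in W_\rho,\ |Y|<1/\rho(b)\}.
\]

Let $f=\sum_\beta f_\beta(b)Y^\beta$ be holomorphic on $\mathcal W_\rho$ and real at real points. Consider a formal series $\sum_{a,\beta}f_{a\beta}(b)\lambda^aY^\beta$, where $a$ runs over a locally finite subset of $[0,\infty)$. We require each $f_{a\beta}$ to be an element of $\mathcal S$, holomorphic on $\Omega_\rho$, divided by a power of $h$. If $f_{a\beta}$ is zero in $\mathbb F$, it vanishes on the connected set $W_\rho$.

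For $b\in W_\rho$, real $n\ge1$, $\delta\ge|\lambda(b)|$ and radii $r=(r_1,\dots,r_e)$, put
\[
\|f\|=\sum_\beta r^\beta\Big(\sum_{a<n}|f_{a\beta}|\delta^a+\Big|f_\beta-\sum_{a<n}f_{a\beta}\lambda^a\Big|\Big(\frac\delta{|\lambda|}\Big)^n\Big).
\]
This norm is submultiplicative, because $|\lambda|\le\delta$. It decreases with $\delta$ and $r$. We say that $f\in R_e^+$ if, for some weight, some $\kappa\ge1$ and some such series,
\begin{equation}\label{eq:class}
\|f\|\le1/\delta\qquad\text{for } r_j=1/\rho(b),\quad\delta=1/(n^\kappa\rho(b)),
\end{equation}
for all $b\in W_\rho$ and $n\ge1$ with $|\lambda(b)|\le\delta$. The choice $n=1$ is always allowed. We identify functions that agree after the weight is enlarged. Then $R_e^+$ is a ring, closed under $\partial/\partial Y_j$ and under real linear changes of $Y$. Put $R_e=R_e^+[1/\lambda]$. The rings $R_l$ with $l<e$ are defined in the same way, using $Y_1,\dots,Y_l$.

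\begin{lemma}\label{lem:ring}
\begin{enumerate}
\item Every real Dulac function of level $k$, composed with $x(b,Y)$, belongs to $R_e$.
\item If all $f_{a\beta}$ are zero in $\mathbb F$, then $f=0$.
\item $R_0$ is a field. If $l\ge1$ and $0\ne f\in R_l$, then after a generic linear change of $Y$, $f$ is a unit times a monic polynomial in $Y_l$ over $R_{l-1}$. Modulo $f$, every element of $R_l$ is a polynomial in $Y_l$ over $R_{l-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $e^{\pm L_j}=\lambda^{\mp c_j}e^{\pm\tilde L_j}$, so it suffices to treat \eqref{eq:coef}. If $c_j>0$, then $\D_j(L_j)$ has the expansion $\sum_aP_a(L_j)e^{-a\tilde L_j}\lambda^{c_ja}$. Apply \eqref{eq:dulac} with the index $\lceil n/c_j\rceil$. It shows that the norm of $\D_j(L_j)$, defined as above but without $Y$, is as small as we like once $\rho$ and $\kappa$ are large.

Hence the Taylor series of $\Phi$ in these arguments converges in norm. Each resulting coefficient of $\lambda^a$ is a finite sum of derivatives of $\Phi$, taken where these arguments vanish, times monomials in $L_j$ and $e^{-\tilde L_j}$. It is thus of lower level, on a neighbourhood independent of $a$. Cauchy's inequalities in $Y$ give \eqref{eq:class}. Taking real parts makes the coefficients real.

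(2) In this case $|f|\le\delta^{-1}(|\lambda|/\delta)^n$. Take $n=|\lambda|^{-1/2\kappa}$. Where $\rho\le|\lambda|^{-1/4}$ and $\re\tau$ is large, we get
\[
|f|\le\exp\big(-e^{\re\tau/2\kappa}\big).
\]
By Lemma \ref{lem:curve}(2), this applies on balls of radius $e^{-\epsilon\re s}$ about the points $\gamma(s)$ of any half-strip, for large $\re s$. So each $f_\beta$, and each of its derivatives in $b$, is $O(\exp(-e^{\re s/4\kappa}))$ on every half-strip.

By the Phragm\'en--Lindel\"of theorem, a holomorphic function with this decay on a half-strip $|\im s|<C$, $C>2\pi\kappa$, is zero. Thus $f_\beta$ vanishes to infinite order at points of $\gamma$, and so on $W_\rho$.

(3) Enlarging $\rho$ and $\kappa$ allows us to replace $\delta$ by any power $\delta^{K_0}$. If the series of $f$ has no terms with $a=0$, this makes $\|f\|$ smaller than any prescribed power of $1/\rho$, uniformly in $n$.

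Let $f\ne0$. By (2) there is a least exponent $a_0$ with a nonzero coefficient. The norm of $f/\lambda^{a_0}$ at index $n$ is $\delta^{-a_0}$ times the norm of $f$ at index $n+a_0$. So $f/\lambda^{a_0}\in R_l^+$, and we may assume $a_0=0$. If $l=0$, divide by the leading coefficient. Then $\|f-1\|\le\frac12$ after enlarging, and $f$ is a unit.

If $l\ge1$, make a linear change of $Y$ and divide by an element of $\mathbb F$. We may then assume that the terms with $a=0$ and $Y_1=\dots=Y_{l-1}=0$ are $Y_l^d$ plus higher powers. The norm of all terms with $a=0$ is at most $\rho$, by \eqref{eq:class} with $n=1$. Choose $r_l=\rho^{-K_1}$ and $r_j=\rho^{-K_2}$ for $j<l$, and replace $\delta$ by $\delta^{K_3}$, where $1\ll K_1\ll K_2\ll K_3$. Then
\[
\|f-Y_l^d\|\le r_l^d/4 .
\]

Taking the quotient in division by $Y_l^d$ has norm at most $r_l^{-d}$. So the usual Neumann series writes any $\varphi$ as $\varphi_1f+\varphi_2$, where $\varphi_2$ is a polynomial in $Y_l$ of degree less than $d$, and $\|\varphi_1\|\le2r_l^{-d}\|\varphi\|$. Each formal coefficient receives only finitely many contributions. Indeed, every iteration raises the order if $Y_l$ is given a small positive order, the other $Y_j$ order $1$, and $\lambda^a$ order $a$. Hence $\varphi_1,\varphi_2\in R_l^+$. For $\varphi=Y_l^d$ we have $\|\varphi_1-1\|\le\frac13$. So $\varphi_1$ is a unit and $\varphi_1f$ is monic.
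\end{proof}

\subsection{Proof of Theorem \ref{thm:tame}}
We carry out the inductive step, using the ring $R_e$ attached to a sequence $x_i$. For $k=0$, invert the unbounded $w_j$ as above. Then $(F_0)$ is the local finiteness of the components of semianalytic sets \cite{BM}. Steps 1 and 2 below prove $(Q_0)$, when $R_e$ is the ring of convergent power series in $Y=z-z^0$.

\textbf{Step 1.} Prime ideals of $R_e$.

By Lemma \ref{lem:ring}(3), the quotient of $R_l$ by a nonzero ideal is, after a linear change, finite over $R_{l-1}$. By induction $R_e$ is noetherian. We claim that for each prime $\q\subset R_e$, the maximal ideal of the local ring $R_\q$ has generators $y_1,\dots,y_d$ such that some $d\times d$ minor of $\partial y/\partial Y$ is not in $\q$.

This is trivial for $\q=0$. Otherwise we may assume that $\q$ contains a monic polynomial in $Y_e$. Put $\q'=\q\cap R_{e-1}$. Choose $P\in\q\cap R_{e-1}[Y_e]$ that represents a nonzero constant multiple of the minimal polynomial of $Y_e$ over the fraction field of $R_{e-1}/\q'$. Then $\q'$ and $P$ generate $\q R_\q$, and $\partial P/\partial Y_e\notin\q$. The claim follows by induction on $e$.

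\textbf{Step 2.} Proof of $(Q_k)$.

Let $x_i$ be regular on a manifold $B^*=\{\psi^*=0,\ h^*\ne0\}$ of level $k$, for a gauge $\omega_i$. In this step ``tiny'' and ``moderate'' refer to $\omega_i$. Since $\tau(x_i)=o(\omega_i)$, the elements of $R_e$ are moderate at $x_i$, and the tiny ones form a prime ideal $\q$.

The reciprocals of the unbounded $w_j$ are not in $\q$. So all Dulac functions in the original variables belong to $R_\q$. Each element of $R_\q$ is holomorphic and moderate on a ball about $x_i$ whose radius is not tiny. Its derivatives are therefore moderate too.

Write $\psi^*=\mathsf Ay$ with a matrix $\mathsf A$ over $R_\q$. At $x_i$ we have $d\psi^*=\mathsf A\,dy$ up to tiny terms, so $\mathsf A$ has a maximal minor that is a unit. Hence we may take the generators to be $(\psi^*,y')$, where $y'$ is part of $y$. The Jacobian of $(\psi^*,y')$ again has a maximal minor that is not tiny.

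Suppose $f\notin(\psi^*)R_\q$. By Krull's intersection theorem there is an $n\ge0$ such that, modulo $(\psi^*)+\q^{n+1}R_\q$, the function $f$ is a homogeneous polynomial of degree $n$ in $y'$ with at least one unit coefficient. Complete $y'$ by some of the $x_j$ to coordinates on $B^*$ near $x_i$, with moderate inverse Jacobian. Then some derivative of $f$ of order $n$ along $B^*$ is not tiny.

So if all tangential derivatives of $f$ are tiny, then $f\in(\psi^*)R_\q$. In that case $f$ vanishes on $B^*$ near $x_i$.

\textbf{Step 3.} Proof of $(F_k)$.

We claim the following for $0\le l\le e$. Given finitely many elements of $R_l$ and a weight $\rho$, there is a connected set of real points of $\mathcal W_\rho$, in the variables $(b,Y_1,\dots,Y_l)$, on which these elements have constant signs and which contains the projections of most $(b_i,Y_i)$.

For $l=0$, the nonzero elements are units, so they have no zeros on $W_{\rho'}$ for a larger weight $\rho'$. Most $b_i$ lie in one component of the real part of $W_{\rho'}$.

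Let $l\ge1$. By Lemma \ref{lem:ring}(3), after a common linear change each nonzero element is a monic polynomial in $Y_l$ times a function without zeros on some $\mathcal W_{\rho'}\subset\mathcal W_\rho$. Choose $c>0$ with $|Y_i|<\lambda(b_i)^c$ for most $i$, and add the polynomials $Y_l\pm\lambda^c$ to the list.

We use cylindrical decomposition \cite[Chapter 5]{BPR}. It provides finitely many polynomials in the coefficients of our monic polynomials with the following property. Over any connected set on which they have constant signs, the real roots of the monic polynomials are continuous functions, with constant number and order. These finitely many polynomials are elements of $R_{l-1}$. Apply the claim to them, with a weight so large that $\lambda^c<1/(2\rho')$ on its domain.

Above the resulting connected set, one of the finitely many graphs or bands between the roots contains most of our points. It is connected and lies in $\{|Y_l|<\lambda^c\}$, and all the signs are constant on it. This proves the claim.

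Now suppose that a set as in Theorem \ref{thm:tame} has infinitely many components, and choose the $x_i$ in distinct ones. Apply the claim with $l=e$ to the defining functions of the set and of the box, and to the reciprocals of the unbounded $w_j$. The image under $x(b,Y)$ of the resulting set is a connected subset of the given set, and it contains most $x_i$. This is a contradiction. \qed

\section{Finiteness near bubble trees}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:main}}
Let $u_i\in\Crit(\E)$ with $\|u_i\|_{W^{m,2}}\le\Lambda$. By Lemma \ref{lem:const}, it suffices to find a subsequence that lies in one component of $\Crit(\E)$. We pass to subsequences without further comment.

Fix $\eta$ so small that Lemma \ref{lem:decay} applies and its constant satisfies $C(\Lambda)\eta^{1/2}\ll\eta_1$, with $\eta_1$ as in Proposition \ref{prop:neck}. Then fix a small $\epsilon$ in Lemma \ref{lem:eps}, depending on $\eta$.

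\textbf{Step 1.} Decomposition into necks and thick parts.

The measures $|\nabla u_i|^{2m}dx$ have bounded mass. Cover $M$ by the interiors of finitely many coordinate cubes. In each cube and each coordinate direction, choose a bounded number of hyperplanes that cut the cube into slabs of mass at most $\epsilon/2$. Mark the vertices of the resulting grids.

A subcube containing at most one marked point meets at most one hyperplane in some direction. It therefore has mass at most $\epsilon$, and Lemma \ref{lem:eps} applies inside it.

We may assume that the marked points are labelled by a fixed finite set and converge, and that all ratios of their distances converge in $[0,\infty]$. A \emph{cluster} is a set $S$ of at least two labels whose diameter tends to zero and is negligible compared with its distance to the other points. Two clusters are nested or disjoint. If $S$ is not maximal, let $\hat S$ be the smallest cluster that strictly contains it. We use a single chart for all clusters with the same limit point.

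Let $a_S$ be one of the points of $S$. For a small constant $c_*$, put
\[
r_S^-=\operatorname{diam}(S)/c_*,\qquad r_S^+=c_*^2\,r^-_{\hat S},\qquad e^{-6L_S}=r_S^-/r_S^+ ,
\]
where $r^-_{\hat S}=1$ for maximal $S$. Then $L_S\to\infty$. The \emph{neck} of $S$ is the set
\[
x=a_S+r_S^+e^{-(t+3L_S)}\Gamma(a_S)\theta,\qquad|t|\le3L_S .
\]
For small $c_*$, the necks are disjoint and contain no marked points, even after being lengthened by $5$ at both ends. By Lemma \ref{lem:eps}, $\|Z\|_1\le\eta$ for $|t|\le 3L_S+1$.

Lemma \ref{lem:decay} now gives $\|Z\|_1\le C\eta^{1/2}e^{-d/2}$ on each neck. In particular
\[
\nu_S:=e^{L_S}q(0)=O(e^{-L_S/2})\to0 .
\]
Hence, on each neck, $u_i$ is the solution of Proposition \ref{prop:neck}, with data in the concentric half of a fixed ball $\mathbb B$.

Remove from $M$ the parts $\{d>3\}$ of all necks. What remains are the \emph{thick parts}: one outer part, and one part inside the neck of each cluster $S$. In the latter we use the coordinates $y$ given by $x=a_S+r_S^-\Gamma(a_S)y$. In these coordinates, every point of the limiting thick part has a neighbourhood that contains at most one marked point. So $u_i$ converges smoothly there, and likewise on the outer part.

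\textbf{Step 2.} Parameters.

For maximal $S$ put $y_S=a_S$. Otherwise define $y_S$ by
\[
a_S=a_{\hat S}+r^-_{\hat S}\,\Gamma(a_{\hat S})\,y_S .
\]
Along the sequence, $y_S$ converges to some $y_S^0$. We now let $y=(y_S)$ vary near $y^0$, and we let all the $L_S$ be large and independent. The formulas above then define a decomposition of $M$. The quantities $a_S$ and $r_S^\pm$ are analytic functions of $y$ and $\lambda_S=e^{-L_S}$, including at $\lambda=0$.

Each thick part is $M$ or a ball, with small ellipsoids removed. These ellipsoids are images of their limits under affine maps close to the identity. Extend the affine maps by fixed cut-off functions. This identifies the disjoint union of the thick parts with a fixed compact manifold $\Sigma$ with boundary, and it preserves the coordinates $(d,\theta)$ near the ends of the necks. The collars are adjacent to $\partial\Sigma$.

After multiplication by $(r_S^-)^{2m}$ on the part of $S$, system \eqref{eq:EL} becomes an elliptic system $\mathsf E(y,\lambda,U)=0$ on $\Sigma$. Let $s=4m+3$. Then $\mathsf E$ is analytic in $(y,\lambda,U)$, for $U\in H^s(\Sigma)$ and with values in $H^{s-2m}(\Sigma)$. The maps $u_i$ give $U_i\to U^0$ in $H^s(\Sigma)$.

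\textbf{Step 3.} Reduction to one Dulac function.

Given $(U,y,\nu,L)$, define the data $\mathbf d_S$ of the neck of $S$ as follows. The centre is $a_S$, the parameter $\nu$ is $\nu_S$, and the $r$-component of $\phi^s$ is $r_S^+$. The vector $p_0$ and the other components of $\phi^s$ and $\phi^u$ are read off from the traces of $U$ at $d=0$. By the choice of $s$, this trace map is compact. Consider the system
\begin{equation}\label{eq:match}
\mathsf E(y,\lambda,U)=0,\qquad U=\mathcal T_S(L_S)(\mathbf d_S)\ \text{ on the collars},\qquad\Pi(U)=U .
\end{equation}

By Step 1, each $u_i$ with large $i$ gives a solution of \eqref{eq:match}. Conversely, take a real solution of \eqref{eq:match} near the limit. Using $U$ on the thick parts and the neck solutions on $\{d\ge1\}$, we obtain a smooth solution $u$ of \eqref{eq:EL} on $M$. It is analytic, and $\Pi(u)=u$ on an open subset of each component of $M$. So $u$ takes values in $N$, and $u\in\Crit(\E)$. This map depends continuously on $(U,y,\nu,L)$.

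By Proposition \ref{prop:neck}, $\mathcal T_S(L)=\mathcal T_S^\infty+\D_S(L)$ with a Dulac curve $\D_S$. Treat $\xi_S=(\D_S(L_S),e^{-L_S})$ as a free parameter in a Banach space. Then \eqref{eq:match} takes the form $\mathsf F(U,y,\nu,\xi)=0$. The map $\mathsf F$ is holomorphic near $(U^0,y^0,0,0)$, takes values in a complexified Hilbert space, and vanishes at that point. Let $\mathsf F'$ be its derivative in $U$ there.

Interior elliptic estimates give
\[
\|\dot U\|_{H^s(\Sigma)}\le C\big(\|D_U\mathsf E\,\dot U\|_{H^{s-2m}}+\|\dot U\|_{H^s(\text{collars})}+\|\dot U\|_{H^{s-1}(\Sigma)}\big).
\]
The second component of $\mathsf F'$ is the restriction to the collars plus a compact operator. Hence $\mathsf F'$ has finite dimensional kernel and closed range.

Project the equation $\mathsf F=0$ orthogonally onto this range. The implicit function theorem solves the projected equation for the component of $U-U^0$ orthogonal to the kernel. The solution is a holomorphic function of $(z,\xi)$, where the finite dimensional variable $z$ consists of $y$, $\nu$ and the kernel component. Let $\Phi(z,\xi)$ be the square of the resulting value of $\mathsf F$, taken with the complex bilinear extension of the inner product.

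For real $(z,L)$ this value of $\mathsf F$ is real. So the solutions of \eqref{eq:match} near the limit correspond to the real zeros of
\[
(z,L)\mapsto\Phi\big(z,(\xi_S(L_S))_S\big)
\]
in a small box. This is a real Dulac function, and by Theorem \ref{thm:tame} its zero set has finitely many components. Each component maps continuously into $\Crit(\E)$. Infinitely many $u_i$ lie in the image of one of them. \qed

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Since $N$ is compact, a bound on an extrinsic energy bounds the $W^{m,2}$ norm. So the first statement follows from Theorem \ref{thm:main}.

Let $u$ solve \eqref{eq:poly}, with $\nabla^mu\in L^2(\R^{2m})$. As $u$ is bounded, the Gagliardo--Nirenberg and Hardy inequalities give $|x|^{j-m}\nabla^ju\in L^2$ for $1\le j\le m$. Hence $u(x/|x|^2)$ belongs to $W^{m,2}$ near the origin. It solves \eqref{eq:poly} away from the origin by conformal covariance. It is a weak solution across the origin, because points have zero $W^{m,2}$ capacity. By \cite{GS} it is smooth.

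So $u$ extends to a smooth critical point of the admissible energy $\frac12\int_{S^{2m}}u\cdot P_{2m}u$, and this energy equals $\frac12\int_{\R^{2m}}|\nabla^mu|^2$. It controls the $W^{m,2}$ norm on $S^{2m}$, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $s$ be large. The Euler--Lagrange operator of $\E(u)-\int f\cdot u$ is a smooth section of the bundle with fibres $H^{s-2m}(u^*TN)$ over $H^s(M,N)\times\mathcal F$. At a zero, $u$ is smooth, and the derivative in $u$ is elliptic and self-adjoint. The derivative in $f$ is minus the tangential projection.

Since $\mathcal F$ is dense in $L^2$, no nonzero Jacobi field is orthogonal to the range of the latter. So the total derivative is surjective. By the Sard--Smale theorem \cite{Sm}, for $f$ in a residual set all critical points are nondegenerate, and hence isolated. For such $f$ the energy is admissible, and every component of its critical set is a point. Theorem \ref{thm:main} gives the result.
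\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:diff}}

Fix $n\ge1$ and put $j=\lceil2(n+1)/c\rceil$. Let $|\im L|<\re L$ with $\re L$ large, and put $T=\kappa_1\log(n|L|)$ with a large constant $\kappa_1$. On the half-strip $\{\re\xi\ge T,\ |\im(\xi-L)|\le\pi\}$ consider the Newton interpolation polynomial
\[
G(\xi)=\sum_{l<j}\binom yl\mathsf D^lf(\xi),\qquad y=\frac{L-\xi}{2\pi i}.
\]
Then $G(L)=f(L)$ if $\re L\ge T$. The polynomials in $L$ that define $G(\xi)$ and $G(\xi+2\pi i)$ interpolate $f$ at $j-1$ common nodes. Hence
\[
E(\xi):=G(\xi+2\pi i)-G(\xi)=\binom{y-1}{j-1}\mathsf D^jf(\xi).
\]
For large $\kappa_1$, all the shifts of $\xi$ used here lie in $\mathcal O$, and
\[
2(|y|+2)e^{-c\re\xi}\le\tfrac12e^{-c(\re\xi-T)/2}.
\]
Since $|\binom yl|\le(|y|+1)^l$, we obtain
\[
\|G(\xi)\|\le C,\qquad\|E(\xi)\|\le Ce^{-(n+1)(\re\xi-T)}.
\]

Let $\xi_0$ be the lower corner of the half-strip. For a $2\pi i$-periodic function $\varphi$ put
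\[
I(\varphi)=\frac1{2\pi i}\int_{\xi_0}^{\xi_0+2\pi i}G\varphi\,d\xi+\frac1{2\pi i}\int_{\xi_0}^{\xi_0+\infty}E\varphi\,d\xi .
\]
For $0\le a<n$ let $P_a(L)=I(e^{a\xi})$. Then $\|P_a(L)\|\le Ce^{aT}$. The derivative of $I(e^{a\xi})$ in $\xi_0$ vanishes. So $\xi_0$ may be kept fixed as $L$ varies locally, and $P_a$ is a polynomial in $L$.

Suppose $\re L\ge T+1$, and let $\varphi(\xi)=(1-e^{\xi-L})^{-1}$. The residue theorem gives $f(L)=I(\varphi)$. We have $|\varphi|\le2$ on the contour, and $\varphi=\sum_{a<n}e^{a(\xi-L)}+e^{n(\xi-L)}\varphi$. Therefore
\[
\Big\|f(L)-\sum_{0\le a<n}P_a(L)e^{-aL}\Big\|\le Cn\,e^{n(T+1-\re L)}.
\]
If $\re L<T+1$, the same inequality follows from the bounds on $f$ and $P_a$.

Letting $L\to+\infty$ shows that the $P_a$ do not depend on $n$. The polynomial $P_0$ is bounded, so it is constant. Since $e^T=(n|L|)^{\kappa_1}$, the map $f-P_0$ satisfies \eqref{eq:dulac} for a suitable $\kappa$. \qed

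\begin{thebibliography}{99}
\bibitem{AS} T. Adachi and T. Sunada, \emph{Energy spectrum of certain harmonic mappings}, Compositio Math. 56 (1985), 153--170.
\bibitem{AY} W. Ai and H. Yin, \emph{Neck analysis of extrinsic polyharmonic maps}, arXiv:1611.00163.
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.
\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{dLG} F. L. de Longueville and A. Gastel, \emph{Conservation laws for even order systems of polyharmonic map type}, Calc. Var. Partial Differential Equations 60 (2021), 138.
\bibitem{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).
\bibitem{DS} L. van den Dries and P. Speissegger, \emph{The real field with convergent generalized power series}, Trans. Amer. Math. Soc. 350 (1998), 4377--4421.
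\bibitem{Fe} P. Feehan, \emph{Relative energy gap for harmonic maps of Riemann surfaces into real analytic Riemannian manifolds}, Proc. Amer. Math. Soc. 146 (2018), 3179--3190.
\bibitem{GS} A. Gastel and C. Scheven, \emph{Regularity of polyharmonic maps in the critical dimension}, Comm. Anal. Geom. 17 (2009), 185--226.
\bibitem{GJMS} C. R. Graham, R. Jenne, L. Mason and G. Sparling, \emph{Conformally invariant powers of the Laplacian, I}, J. London Math. Soc. 46 (1992).
\bibitem{GXZ} C.-Y. Guo, C.-L. Xiang and G.-F. Zheng, \emph{$L^p$ regularity theory for even order elliptic systems with antisymmetric first order potentials}, J. Math. Pures Appl. 165 (2022).
\bibitem{HM} P. Hornung and R. Moser, \emph{Energy identity for intrinsically biharmonic maps in four dimensions}, Anal. PDE 5 (2012).
\bibitem{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Transl. Math. Monogr. 94, Amer. Math. Soc., 1991.
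\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. 636 (2009).
\bibitem{LR} T. Lamm and T. Rivi\`ere, \emph{Conservation laws for fourth order systems in four dimensions}, Comm. Partial Differential Equations 33 (2008).
\bibitem{LaR} P. Laurain and T. Rivi\`ere, \emph{Energy quantization for biharmonic maps}, Adv. Calc. Var. 6 (2013).
\bibitem{Lin} F.-H. Lin, \emph{Mapping problems, fundamental groups and defect measures}, Acta Math. Sin. 15 (1999).
\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958).
\bibitem{Ne} A. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).
\bibitem{OA} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, github.com/openai/math.
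\bibitem{Ri} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).
\bibitem{Ru} M. Rupflin, \emph{Low energy levels of harmonic spheres in analytic manifolds}, J. Funct. Anal. 289 (2025), 111006.
\bibitem{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967).
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem{WZ} C. Wang and S. Zheng, \emph{Energy identity of approximate biharmonic maps to Riemannian manifolds and its application}, J. Funct. Anal. 263 (2012).
\bibitem{Wi} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).
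\end{thebibliography}

\end{document}
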